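\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\PSL}{\mathrm{PSL}(2,\mathbb{R})}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\nf}{\mathrm{nf}}
\newcommand{\Dom}{\mathrm{Dom}}
\newcommand{\Adm}{\mathrm{Adm}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
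\newcommand{\sm}{\smallsetminus}

\title[Representations dominated by a given hyperbolic surface]{Compact anti-de Sitter $3$-manifolds and the representations dominated by a given hyperbolic surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $j$ be a Fuchsian representation of a closed surface group. We prove that the representations into $\PSL$ strictly dominated by $j$ form a space homeomorphic to the space of all non-Fuchsian representations. In particular, those of a given Euler class form a connected set. The homeomorphism depends continuously on $j$ and is equivariant under the mapping class group, so the deformation space of compact anti-de Sitter $3$-manifolds fibering over the surface is a trivial bundle over Teichm\"uller space. The theorem holds for representations into the isometry group of any rank-one symmetric space of noncompact type.
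\end{abstract}

\maketitle

\section{Introduction}

Fix $g\geq 2$. We write $\Gamma$ for the fundamental group of the closed oriented surface $\Sigma$ of genus $g$, and $\Mod$ for its mapping class group. Points of the Teichm\"uller space $\T$ are represented by holonomies $j:\Gamma\to\PSL$. Let $X$ be a rank-one symmetric space of noncompact type, scaled so that the maximum of its sectional curvature is $-1$, and let $G$ be an open subgroup of $\Isom(X)$. The main example is $X=\HH^2$ and $G=\PSL$.

An element of $\Hom:=\Hom(\Gamma,G)$ is called \emph{Fuchsian} if it preserves a totally geodesic plane of curvature $-1$ and acts on it faithfully and properly discontinuously. We denote by $\Hom^{\nf}$ the set of non-Fuchsian representations, and by $\Rep^{\nf}$ its quotient by conjugation.

\subsection{Domination by a given hyperbolic surface}

Let $\lambda_\rho(\gamma)$ be the translation length of $\rho(\gamma)$. One says that $j\in\T$ \emph{strictly dominates} $\rho\in\Hom$ if
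\begin{equation}\label{eq:dom}
\sup_{\gamma\in\Gamma\sm\{1\}}\ \frac{\lambda_\rho(\gamma)}{\lambda_j(\gamma)}<1 .
\end{equation}
Fuchsian representations are never strictly dominated \cite{thu86}. The dominating pairs thus form a subset
$$\Dom\subset\T\times\Rep^{\nf},$$
and we write $\Dom(j)\subset\Rep^{\nf}$ for its fiber over $j$.

For $G=\PSL$, Gu\'eritaud--Kassel--Wolff \cite{gkw15} proved that both projections of $\Dom$ are onto, and that $\Dom(j)$ contains representations of every nonextremal Euler class. The second projection is now well understood. Deroin--Tholozan \cite{dt16} proved its surjectivity independently, for all Hadamard manifolds of curvature $\leq-1$. Tholozan \cite{tho17} then showed that it is a trivial bundle with fiber $\T$. There are related results for $\mathrm{CAT}(-1)$ spaces \cite{mb20}, for punctured surfaces \cite{sag23}, and for domination between non-Fuchsian representations \cite{dms25}.

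Tholozan's trivialization fixes $\rho$ and moves $j$, so it does not describe the fibers $\Dom(j)$ of the first projection. As far as we know, it was open even whether the representations of a given Euler class in $\Dom(j)$ form a connected set. We determine these fibers, for all $j$ and all $G$.

\begin{theorem}\label{thm:main}
There is a $\Mod$-equivariant homeomorphism
$$\T\times\Rep^{\nf}\longrightarrow\Dom,\qquad (j,[\rho])\longmapsto\big(j,h_j([\rho])\big).$$
For every $j\in\T$, the homeomorphism $h_j:\Rep^{\nf}\to\Dom(j)$ is a homotopy inverse of the inclusion $\Dom(j)\subset\Rep^{\nf}$.
\end{theorem}

The same statement holds if the quotient by conjugation is replaced with the character variety (Section~\ref{sub:char}). In particular, each $j$ strictly dominates a nonempty connected subset of each connected component of $\Rep^{\nf}$.

\subsection{Sublevel sets of the Lipschitz constant}

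Let $C(j,\rho)$ be the infimum of the Lipschitz constants of $(j,\rho)$-equivariant maps $\HH^2\to X$. Condition \eqref{eq:dom} is equivalent to $C(j,\rho)<1$; see \cite{kas09,gk17,tho17}, or Section~\ref{sub:opt} below. Theorem~\ref{thm:main} comes from the case $c=1$ of the following result, which says that $C(j,\cdot)$ behaves like a function with no critical value in $[1,+\infty)$, apart from the one due to $j$ itself.

\begin{theorem}\label{thm:flow}
Let $c\geq 1$. Set $\Omega=\T\times\Hom^{\nf}$ if $c=1$ and $\Omega=\T\times\Hom$ if $c>1$, and let $D=\{C<c\}\subset\Omega$. There is a flow $(\Phi_t)_{t\in\R}$ on $\Omega$, preserving the coordinate $j$ and commuting with conjugation by $G$, such that:
\begin{enumerate}
\item $C$ decreases strictly along each trajectory as long as $C\geq c$, and each trajectory eventually lies in $D$;
\item for some continuous $G$-invariant function $s:\Omega\to[0,+\infty)$, the map $h(x)=\Phi_{s(x)}(x)$ is a homeomorphism from $\Omega$ onto $D$;
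\item the maps induced by $\Phi_t$ and $h$ on $\Omega/G$ commute with $\Mod$.
\end{enumerate}
The flow, the map $h$, and its inverse are smooth.
\end{theorem}

Smoothness at singular points of $\Hom$ is defined in Section~\ref{sub:char}.

The range $c\geq1$ cannot be enlarged uniformly in the genus. Indeed, for $G=\PSL$, integrating the Jacobian of an equivariant map gives
$$|\mathrm{eu}(\rho)|\leq(2g-2)\,C(j,\rho)^2 .$$
For any $c<1$ and large $g$, the set $\{C<c\}$ therefore misses the component of Euler class $2g-3$.

Nor can $X$ be an arbitrary Hadamard manifold of curvature $\leq-1$, as it can for the second projection. If $G=\Isom(X)$ is discrete and cocompact, then $\Dom(j)$ is finite while $\Rep^{\nf}$ is infinite.

\subsection{Idea of the proof}

When $C(j,\rho)\geq1$, an optimal Lipschitz map stretches some geodesics by the maximal factor. As in \cite{thu86,kas09,gk17}, these geodesics form a lamination, together with some isometrically embedded pieces if $C(j,\rho)=1$. To lower $C$ we must shorten all of them at once. Thurston does this in Teichm\"uller space by using the hyperbolic structure of the target surface. Here $\rho$ may be nondiscrete, or even abelian, and there is no target surface.

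We use instead Goldman's twist vector fields \cite{gol86} along closed curves, not necessarily simple. For any measured lamination that is maximally stretched, we construct a curve that crosses it almost tangentially and always from the same side. Twisting along this curve changes the length of the lamination to first order. Strip deformations reduce the isometric pieces to this case, and convexity then gives one combination of twists that shortens everything. These combinations can be chosen with locally bounded coefficients. Since twists preserve the Fuchsian locus, the resulting flow never runs into it and reaches $\{C<1\}$ in finite time.

\subsection{An application to compact anti-de Sitter $3$-manifolds}

Take $G=\PSL$. The group $G\times G$ acts by left and right multiplication on $G$, which is a model of anti-de Sitter $3$-space. By \cite{kr85,kli96,kas09}, compact anti-de Sitter $3$-manifolds are, up to finite covers, the quotients of $G$ by the groups $(j,\rho)(\Gamma)$ with $(j,[\rho])\in\Dom$, for varying $g$. Such a quotient is a circle bundle over the hyperbolic surface $j(\Gamma)\backslash\HH^2$.

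For $|k|<2g-2$, the representations of Euler class $k$ form a connected component $\Rep_k$ of $\Rep^{\nf}$ \cite{gol88}. Set $\Adm_k=\Dom\cap(\T\times\Rep_k)$. The topology of $\Adm_k$, asked for in \cite[\S2.3]{bar12}, was found in \cite{tho17}. We describe the part of it lying over a given hyperbolic surface.

\begin{corollary}\label{cor:ads}
For $|k|<2g-2$, the projection $\Adm_k\to\T$ is a $\Mod$-equivariantly trivial bundle with fiber $\Rep_k$. In particular its fibers are connected. If $k\neq0$, then the fiber over any $j\in\T$ is diffeomorphic to a complex vector bundle of rank $g-1+|k|$ over the symmetric product $\mathrm{Sym}^{2g-2-|k|}(\Sigma)$, and its closure in $\Rep_k$ is a compact topological manifold with boundary $\{C(j,\cdot)=1\}$.
\end{corollary}

Together with \cite{tho17}, this shows that the two surjections of \cite[Cor.\,1.3]{gkw15} are both trivial bundles.

\subsection{Organization of the paper}

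Section~\ref{sec:rem} collects what we need on character varieties, optimal maps, and twists. Section~\ref{sec:short} shows that the stretched geodesics can be shortened. Section~\ref{sec:flow} constructs the flow and proves the results above.

\section{Reminders and useful facts}\label{sec:rem}

\subsection{Geometry of $X$}\label{sub:X}

Let $\g$ be the Lie algebra of $G$. For an oriented geodesic line $L\subset X$, let $B(L)\in\g$ be the infinitesimal transvection of unit speed along $L$. Let $\la\cdot,\cdot\ra$ be the multiple of the Killing form for which $\la B(L),B(L)\ra=1$. Then $\la Z,B(L)\ra$ is the component along $L$ of the Killing field $Z\in\g$, at any point of $L$.

Translation length is continuous on $G$, and an isometry $\sigma$ is \emph{hyperbolic} if its translation length is positive. We then write $B(\sigma)$ for the value of $B$ on its oriented axis. On the open set of hyperbolic isometries, the translation length and $B$ are smooth, and $B$ is equivariant under conjugation. We fix $o\in X$ and use two standard facts.
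\begin{enumerate}
\item[(F1)] If $\sigma_n o\to\eta^+$ and $\sigma_n^{-1}o\to\eta^-$ for distinct points $\eta^\pm\in\partial_\infty X$, then $\sigma_n$ is hyperbolic for large $n$, and its oriented axis tends to the line from $\eta^-$ to $\eta^+$.
\item[(F2)] The endpoints of a curve of geodesic curvature $\leq\kappa<1$ are at distance at least $\sqrt{1-\kappa^2}$ times its length.
\end{enumerate}
To see (F2), let $r$ be the distance to the initial point and write $r'=\cos\theta$. Hessian comparison gives $r''\geq\sin\theta\,(\sin\theta-\kappa)$, so $r'$ never drops below $\sqrt{1-\kappa^2}$.

\subsection{The character variety}\label{sub:char}

We view $\Hom$ as a closed subset of $G^{2g}\subset\mathrm{End}(\g)^{2g}$. By Luna \cite{lun75} and Richardson--Slodowy \cite[\S7]{rs90}, the closure of each conjugacy class contains a unique closed class, and the resulting quotient $\pi:\Hom\to\X$ is Hausdorff. Moreover, finitely many invariant polynomials induce a proper map $P:\X\to\R^N$ with finite fibers. Continuous invariant functions, such as $\rho\mapsto\lambda_\rho(\gamma)$, descend to $\X$; this also holds over open subsets of $\X$. We set
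$$Y=\T\times\X .$$

A map defined on an open subset of $\T\times\Hom$ is \emph{smooth} if it extends locally to a smooth map on $\T\times G^{2g}$. A function on an open subset of $Y$ is smooth if its lift is. There are smooth bump functions with small support around any $z\in\X$. Indeed, by properness and finiteness, the preimage under $P$ of a small ball around $P(z)$ is a disjoint union of small neighborhoods of the points of $P^{-1}(P(z))$. Pull back a bump function of the ball to one of them, and extend it by zero. Hence open subsets of $Y$ carry smooth partitions of unity. These can be chosen $\Mod$-equivariant for equivariant covers, because $\Mod$ acts properly on $\T$.

A representation without a fixed point in $\partial_\infty X$ has a closed conjugacy class, and a representation with such a fixed point satisfies $\lambda_\rho=0$ on commutators. So the fiber of $\pi$ through a Fuchsian representation is a single conjugacy class.

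\subsection{Optimal maps and stretched geodesics}\label{sub:opt}

The function $C$ is continuous on $\T\times\Hom$ \cite[Appendix]{tho17}, so it descends to $Y$. A \emph{model} of $y=(j,z)\in Y$ is a pair $(\rho,f)$ where $\pi(\rho)=z$ and $f:\HH^2\to X$ is $(j,\rho)$-equivariant and $C(y)$-Lipschitz.

\begin{remark}\label{rem:compact}
After conjugation, we may assume that an equivariant map sends a given point of $\HH^2$ to $o$. The Arzel\`a--Ascoli theorem then gives the following.
\begin{enumerate}
\item[(a)] For any $(j,\rho)$, the point $(j,\pi(\rho))$ has a model $(\rho',f)$ with $\rho'$ in the closure of the conjugacy class of $\rho$.
\item[(b)] If $y_n\to y$, then suitable conjugates of any models of the $y_n$ converge, along a subsequence, to a model of $y$.
\item[(c)] For fixed $j$ and $R$, the representations with $C(j,\rho)\leq R$ are all conjugate into one compact subset of $\Hom$. In particular $C(j,\cdot)$ is proper on $\X$.
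\end{enumerate}
\end{remark}

Let $\Delta\subset\{C=1\}$ be the set of points of $Y$ having a model in which $f$ is an isometric embedding. It is closed by (b). Its projection to $\X$ is the Fuchsian locus. This projection is proper, since $\lambda_\rho=\lambda_j$ on $\Delta$. Thus $\Hom^{\nf}$ is the preimage of an open subset of $\X$.

Given a model $(\rho,f)$ of $y$, a geodesic line $\ell\subset\HH^2$ is \emph{stretched} if $f$ multiplies all distances on $\ell$ by $C(y)$. Then $f(\ell)$ is a geodesic line. If $\ell$ is oriented, we write $\ell^\pm\in\partial_\infty X$ for the endpoints of $f(\ell)$ and set $B(\ell)=B(f(\ell))$. Two lines \emph{cross} if they meet transversely. We identify laminations of $\Sigma$ with their lifts to $\HH^2$.

For real hyperbolic targets, the next lemma is essentially contained in \cite{kas09,gk17}, and the extension to curvature $\leq-1$ is pointed out in \cite{tho17}. We include a proof.

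\begin{lemma}\label{lem:stretch}
Let $(\rho,f)$ be a model of a point $y$ with $C=C(y)\geq1$.
\begin{enumerate}
\item There is a stretched line.
\item Suppose $y\notin\Delta$. The stretched lines that cross no stretched line form a nonempty geodesic lamination $\Lambda_f$. The map $f$ is an isometric embedding on each component of $\HH^2\sm\Lambda_f$ that contains a stretched line.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose not. By compactness, all segments of some fixed length are expanded by a factor uniformly less than $C$. Hence there are $0<C'<C$ and $R>0$ such that $d(f(p),f(q))\leq C'd(p,q)$ whenever $d(p,q)\geq R$. By residual finiteness, $\Gamma$ has a finite-index subgroup $\Gamma_1$ whose nontrivial elements satisfy $\lambda_j\geq4CR/(C-C')$. Set $\varepsilon=(C-C')R/(2C)$.

Given $p\in\HH^2$, choose a maximal $\Gamma_1$-invariant $R$-separated set $N\ni p$. Every point is within distance $R$ of $N$. Define $F_p$ to be equal to $f(n)$ on the $\varepsilon$-ball around each $n\in N$. This map is $C$-Lipschitz and $\Gamma_1$-equivariant, and we extend it one orbit at a time, keeping both properties.

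Since $C\geq1$, the Kirszbraun theorem of Lang--Schroeder \cite{ls97} applies: a $1$-Lipschitz map from a subset of a space of curvature $\geq-1$ to a complete $\mathrm{CAT}(-1)$ space extends to a $1$-Lipschitz map. So $F_p$ has a $C$-Lipschitz extension to any new point $q$, with some value $q'$. Comparing with a point of $N$ within distance $R$ of $q$, we find for $\gamma\in\Gamma_1\sm\{1\}$ that
$$d(q',\rho(\gamma)q')\leq 4CR+C'd(q,j(\gamma)q)\leq C\,d(q,j(\gamma)q).$$
Thus the equivariant extension to the orbit of $q$ is $C$-Lipschitz. Treating a countable dense set in this way defines $F_p$ on $\HH^2$.

Now choose finitely many points $p$ whose open $\varepsilon$-balls cover $\Sigma$. Consider the maps $\rho(\delta)\circ F_p\circ j(\delta)^{-1}$ for $\delta\in\Gamma/\Gamma_1$, say $n$ maps in all. Near any point, one of them is constant. The distance between two barycenters in $X$ is at most the mean distance between corresponding points \cite{stu03}. So the barycenter of these maps is $(1-1/n)C$-Lipschitz. It is also $\Gamma$-equivariant, contradicting the definition of $C$.

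(2) Suppose that stretched lines $\ell,\ell'$ cross at an angle $\theta$, and let $\theta'$ be the corresponding angle between their images. Apply the hinge comparison to points of $\ell$ and $\ell'$ at distance $r$ from the crossing, and let $r\to+\infty$. Doing this for both supplementary angles gives
$$\sin(\theta'/2)\leq\sin(\theta/2)^C,\qquad\cos(\theta'/2)\leq\cos(\theta/2)^C .$$
Hence $C=1$ and $\theta'=\theta$, and all these hinge comparisons are equalities. By the equality case \cite[II.2.9--2.10]{bh99}, and because totally geodesic germs in $X$ extend to complete totally geodesic subspaces, $f$ agrees on $\ell\cup\ell'$ with an isometric embedding $\iota:\HH^2\to X$.

The closed set $\{f=\iota\}$ is convex, because $f$ is $1$-Lipschitz. Let $K$ be the convex hull of its ideal points. Then $K\neq\HH^2$, since $y\notin\Delta$. A stretched line meeting the interior of $K$ has $f=\iota$ on a segment, hence on the whole line, so it lies in $K$. It is then crossed by another line of $K$. It follows that the boundary lines of $K$ belong to $\Lambda_f$, and that the interior of $K$ is a component of $\HH^2\sm\Lambda_f$.

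Finally, $\Lambda_f$ is closed because crossing is an open condition. It is nonempty by the above if some crossing occurs, and by (1) otherwise.
\end{proof}

A line with unit-speed parametrization $p(t)$ is \emph{recurrent} if there are $\gamma_n\in\Gamma$ and $t_n\to+\infty$ such that $j(\gamma_n)^{-1}p(t_n+\cdot)\to p(\cdot)$. We call $(\gamma_n,t_n)$ a \emph{closing sequence}.

\begin{lemma}\label{lem:closing}
Let $(\gamma_n,t_n)$ be a closing sequence of a stretched line $\ell$, with $C(y)\geq1$. Then $\rho(\gamma_n)$ is hyperbolic for large $n$, and
$$B(\rho(\gamma_n))\to B(\ell),\qquad\lambda_\rho(\gamma_n)=C(y)\,t_n+o(1).$$
\end{lemma}

\begin{proof}
The geodesics $\rho(\gamma_n)^{-1}f(p(t_n+\cdot))$ converge to $f(p(\cdot))$. So, for $q=f(p(0))$, we have $d(\rho(\gamma_n)q,f(p(t_n)))\to0$ and $\rho(\gamma_n)^{\pm1}q\to\ell^\pm$. By (F1), the axes converge to $f(\ell)$, which contains $q$. Both assertions follow.
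\end{proof}

Since also $\lambda_j(\gamma_n)=t_n+o(1)$, and some stretched line is recurrent, the supremum in \eqref{eq:dom} equals $C(j,\rho)$ whenever $C(j,\rho)\geq1$. It is always at most $C(j,\rho)$. So \eqref{eq:dom} is indeed equivalent to $C(j,\rho)<1$.

\subsection{Twist vector fields}\label{sub:twist}

The velocity of a path $(\rho_t)$ of representations is the cocycle $u(\alpha)=\frac{d}{dt}\rho_t(\alpha)\rho_0(\alpha)^{-1}|_{t=0}$, with values in $\g$.

Let $\Sigma^\circ$ be $\Sigma$ minus an open disc, with basepoint on the boundary, so that $G^{2g}=\Hom(\pi_1\Sigma^\circ,G)$. Represent each nontrivial conjugacy class $\gamma$ of $\Gamma$ by an immersed loop in the interior of $\Sigma^\circ$. Suppose that $\rho\in G^{2g}$ sends this loop to a hyperbolic isometry. For a based loop $\alpha$ transverse to $\gamma$, set
$$u_\gamma(\alpha)=\sum_{p\in\alpha\cap\gamma}\varepsilon_p\,B(\rho(\gamma_p)).$$
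Here $\gamma_p$ follows $\alpha$ up to $p$, goes around $\gamma$, and returns; the sign $\varepsilon_p$ is $+1$ if $\alpha$ crosses $\gamma$ from right to left, and $-1$ otherwise. In the universal cover this is a signed count of the lifts of $\gamma$ crossed by a lift of $\alpha$. It therefore defines a cocycle on $\pi_1\Sigma^\circ$.

We obtain a smooth $G$-invariant vector field $W_\gamma$ on an open subset of $G^{2g}$. Since $u_\gamma$ vanishes on the boundary loop, $W_\gamma$ preserves the holonomy of that loop, and so it preserves $\Hom$. On $\Hom$ it is Goldman's Hamiltonian vector field of the length of $\gamma$ \cite{gol86}, up to normalization. It has two further properties.
\begin{enumerate}
\item[(T1)] On $\Hom$, changing the loop by a free homotopy in $\Sigma$ changes $u_\gamma$ by the coboundary of a fixed finite signed sum of vectors $B(\rho(\gamma'))$, with $\gamma'$ conjugate to $\gamma$. So an orientation-preserving automorphism $\phi$ of $\Gamma$ takes $W_\gamma$ to $W_{\phi(\gamma)}$, up to such a coboundary.
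\item[(T2)] If $H\subset G$ is the stabilizer of a totally geodesic plane, then $W_\gamma$ is tangent to $H^{2g}$. Indeed, the axis of a hyperbolic element of $H$ lies in the plane, and transvections along it preserve the plane.
\end{enumerate}

\section{Shortening the stretched geodesics}\label{sec:short}

A \emph{current} is a $\Gamma$-invariant Radon measure $\mu$ on the space of unoriented lines of $\HH^2$. Its product with arclength defines a finite measure $m_\mu$ on $T^1\Sigma$, invariant under the geodesic flow and the flip. The mass of $m_\mu$ is the \emph{length} of $\mu$. Currents and laminations for different $j$ are identified through the boundary at infinity. The currents of length $1$ form a compact set, locally uniformly in $j$ \cite{bon88}.

Let $(\rho,f)$ be a model of a point $y$ with $C(y)\geq1$. A current is \emph{stretched} if all lines in its support are. The set $M(y)$ of stretched currents of length $1$ is compact and convex, and it is nonempty by Lemma~\ref{lem:stretch}.

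For a cocycle $u\in Z^1(\Gamma,\g)$, choose a smooth map $\xi:\HH^2\to\g$ such that
\begin{equation}\label{eq:xi}
\xi(j(\alpha)p)=\Ad(\rho(\alpha))\,\xi(p)+u(\alpha)\qquad(\alpha\in\Gamma).
\end{equation}
For a stretched current $\mu$, set
\begin{equation}\label{eq:pair}
\la\mu,u\ra=\int_{T^1\Sigma}\la d\xi(v),B(\ell_v)\ra\,dm_\mu(v),
\end{equation}
where $\ell_v$ is the oriented line tangent to $v$. This is an analogue of the diffused Margulis invariant of \cite{glm09}; see also \cite{du24} for pairs of hyperbolic surfaces. Since $B(\ell_v)$ is constant along the flow, \eqref{eq:pair} depends neither on $\xi$ nor on the choice of $u$ in its cohomology class. If $\mu$ is a closed geodesic $\beta$ of weight $1$, it equals the derivative $\la u(\beta),B(\rho(\beta))\ra$ of $\lambda_\rho(\beta)$.

When $\lambda_\rho(\gamma)>0$ we write $\la\mu,\gamma\ra_y=\la\mu,u_\gamma\ra$. We extend this notation linearly to \emph{weighted curves}, that is, finite real combinations of nontrivial conjugacy classes. Lemma~\ref{lem:cont} will show that $M(y)$ and $\la\mu,\gamma\ra_y$ do not depend on the model. This section proves the following.

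\begin{proposition}\label{prop:short}
For any $y_0\in Y$ with $C(y_0)\geq1$, there are an open neighborhood $U$ of $y_0$ and a finite set $\A$ of weighted curves such that:
\begin{enumerate}
\item all curves occurring in $\A$ have hyperbolic holonomy on $\overline U$;
\item for each $y\in U\sm\Delta$ with $C(y)\geq1$, some $a\in\A$ satisfies $\la\mu,a\ra_y<-1$ for all $\mu\in M(y)$.
\end{enumerate}
\end{proposition}

It is important that $y_0$ is allowed to lie in $\Delta$.

\subsection{First variation}

\begin{lemma}\label{lem:var}
Let $(\rho,f)$ be a model of $y$, with $C=C(y)\geq1$, and let $\mu\in M(y)$. If $(\rho_t)$ is a smooth path in $\Hom$ with $\rho_0=\rho$ and velocity $u$, then
$$C(j,\rho_t)\geq C+t\,\la\mu,u\ra-O(t^2).$$
\end{lemma}

\begin{proof}
The principal $G$-bundles over $\Sigma$ defined by the $\rho_t$ form a smooth family, so they are smoothly isomorphic. This gives maps $\sigma_t:\HH^2\to G$, smooth in all variables, with $\sigma_0=1$ and
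$$\sigma_t(j(\alpha)p)=\rho_t(\alpha)\,\sigma_t(p)\,\rho(\alpha)^{-1}.$$
The map $\xi=\partial_t\sigma_t|_{t=0}$ satisfies \eqref{eq:xi}, and $f_t(p)=\sigma_t(p)\cdot f(p)$ is $(j,\rho_t)$-equivariant.

Let $p(r)$ be a stretched line $\ell$, parametrized by arclength. The curve $r\mapsto f_t(p(r))$ is smooth. Its geodesic curvature is $O(t)$ and its speed is
$$C+t\,\la d\xi(p'(r)),B(\ell)\ra+O(t^2).$$
These estimates are uniform in $\ell$ and $r$, since $\Sigma$ is compact. By (F2), the distance from $f_t(p(0))$ to $f_t(p(R))$ is at least $1-O(t^2)$ times the integral of the speed over $[0,R]$. On the other hand, any $L$-Lipschitz $(j,\rho_t)$-equivariant map is at bounded distance from $f_t$, so this distance is at most $LR+O(1)$. Integrate against $m_\mu$, divide by $R$, and let $R\to+\infty$.
\end{proof}

For twists, \eqref{eq:pair} becomes a version of the cosine formula of Kerckhoff and Wolpert \cite{ker83,wol82}. Let $A_\gamma\subset\HH^2$ be the oriented axis of $j(\gamma)$, and let $\mathcal{G}_\gamma$ be the set of lines crossing it. Orient each $\ell\in\mathcal{G}_\gamma$ so that $A_\gamma$ crosses $\ell$ from left to right. Then
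\begin{equation}\label{eq:cos}
\la\mu,\gamma\ra_y=\int_{\mathcal{G}_\gamma/\la\gamma\ra}\la B(\ell),B(\rho(\gamma))\ra\,d\mu(\ell).
\end{equation}
To prove this, take a smooth step function of the signed distance to $j(\delta)A_\gamma$, going from $0$ on the right to $1$ on the left, and call it $\theta_\delta$. Up to a coboundary, $u_\gamma$ is represented by
$$\xi(p)=\sum_{\delta\in\Gamma/\la\gamma\ra}\big(\theta_\delta(p)-\theta_\delta(p_0)\big)\,B(\rho(\delta\gamma\delta^{-1})),$$
for any fixed $p_0\in\HH^2$. Unfold \eqref{eq:pair} to $\la\gamma\ra\backslash T^1\HH^2$ and integrate along each line. The axis itself contributes nothing. The other lines asymptotic to it have measure zero, by Poincar\'e recurrence. This gives \eqref{eq:cos}.

\begin{lemma}\label{lem:cont}
The set $M(y)$ and the numbers $\la\mu,\gamma\ra_y$ do not depend on the model of $y$. Suppose that $y_n\to y$ in $\{C\geq1\}$ and that $\mu_n\in M(y_n)$ converges to $\mu$. Then $\mu\in M(y)$, and $\la\mu_n,\gamma\ra_{y_n}\to\la\mu,\gamma\ra_y$ whenever $\gamma$ is hyperbolic at $y$.
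\end{lemma}

\begin{proof}
Let $(\rho,f)$ and $(\rho',f')$ be two models, and let $\mu$ be stretched by $f$. Then $\mu$-almost every line $\ell$ is recurrent. Let $p(t)$ parametrize $\ell$, with closing sequence $(\gamma_n,t_n)$. Since $\lambda_{\rho'}=\lambda_\rho$, Lemma~\ref{lem:closing} gives
$$d\big(f'(p(0)),f'(p(t_n))\big)\geq\lambda_{\rho'}(\gamma_n)-o(1)=C(y)\,t_n-o(1).$$
The quantity $C(y)t-d(f'(p(0)),f'(p(t)))$ is nonnegative and nondecreasing in $t\geq0$, so it vanishes. The origin of $\ell$ was arbitrary, hence $f'$ stretches $\ell$. Thus $f'$ stretches $\mu$.

By Lemma~\ref{lem:closing} again, the integrand of \eqref{eq:cos} at $\ell$ is, up to a sign depending only on orientations in $\HH^2$, the limit of $\la B(\rho(\gamma_n)),B(\rho(\gamma))\ra$. Each term is a continuous invariant function of $\rho$ on the set where $\gamma_n$ and $\gamma$ are hyperbolic. It therefore takes the same value at $\rho'$.

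For the last assertion, choose convergent models by Remark~\ref{rem:compact}(b). A limit of stretched lines is stretched, so $\mu\in M(y)$. The maps $\xi$ written above converge in $C^1$ on compact sets, so the integrals \eqref{eq:pair} converge.
\end{proof}

\subsection{Measured laminations}

\begin{lemma}\label{lem:lam}
Let $C(y)\geq1$, and let $\mu\neq0$ be a stretched current whose support is a lamination. Then some $\gamma$, hyperbolic at $y$, satisfies $\la\mu,\gamma\ra_y\neq0$.
\end{lemma}

\begin{proof}
Fix a model $(\rho,f)$. We omit $j$ from the notation for the action of $\Gamma$ on $\HH^2$. The support of $\mu$ is a finite disjoint union of minimal laminations of $\Sigma$.

\emph{First case: some minimal component is not a closed geodesic.} Let $\ell$ be an oriented recurrent leaf of this component, with closing sequence $(\gamma_n,t_n)$. The oriented leaves $\ell_n=\gamma_n^{-1}\ell$ converge to $\ell$ and are distinct from it. After passing to a subsequence, they all lie on one side of $\ell$. We treat the left side; the other case only changes the sign of the result.

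For large $n$, the half-plane to the right of $\ell$ is contained in the half-plane to the right of $\ell_n$, so $\gamma_n$ maps it into itself. Moreover $\gamma_n$ fixes no endpoint of $\ell$, because $\ell$ is not asymptotic to a closed geodesic. Hence $A_{\gamma_n}$ crosses $\ell$ from left to right.

Up to translation by $\gamma_n$, every leaf of $\mu$ crossing $A_{\gamma_n}$ lies between $\ell_n$ and $\ell$. Such leaves converge uniformly to $\ell$, with its orientation, as $n\to+\infty$. By Lemma~\ref{lem:closing}, the integrand of \eqref{eq:cos} for $\gamma_n$ tends uniformly to $\la B(\ell),B(\ell)\ra=1$ on the support of $\mu$. The domain of integration has positive measure, since $\ell$ is in the support. So $\la\mu,\gamma_n\ra_y>0$ for large $n$.

\emph{Second case: $\mu$ is a weighted multicurve.} Let $\ell$ be an oriented leaf in $\HH^2$, and let $R$ be the complementary component immediately to its right. Orient the boundary lines of $R$ so that $R$ is on their left. We claim that one of these lines $\ell'$ satisfies
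\begin{equation}\label{eq:step}
(\ell')^+\neq\ell^- .
\end{equation}
Otherwise the stabilizer $\Gamma_R$ of $R$ fixes $\ell^-$ under $\rho$, and this is the attracting point of every oriented boundary curve of $\Gamma_R\backslash\overline R$. The Busemann homomorphism $\Gamma_R\to\R$ at $\ell^-$ then takes nonzero values of the same sign on all these curves. This is impossible, as their sum is zero in homology. The claim follows. Note that \eqref{eq:step} prevents $\ell'$ from being $\ell$ with the reverse orientation.

We call $\ell'$ a \emph{successor} of $\ell$. There are finitely many $\Gamma$-orbits of oriented leaves. So we can find oriented leaves $(\ell_i)_{i\in\mathbb Z}$, an integer $r\geq1$, and $\delta\in\Gamma$, such that $\ell_{i+1}$ is a successor of $\ell_i$ and $\ell_{i+r}=\delta\ell_i$ for all $i$. Let $c_i$ be the generator of the stabilizer of $\ell_i$ that translates in the positive direction. Then $\rho(c_i)$ is hyperbolic, with attracting point $\ell_i^+$ and repelling point $\ell_i^-$. Set
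$$\gamma_n=c_0^{2n}\cdots c_{r-1}^{2n}\,\delta,\qquad L_i=c_0^{2n}\cdots c_{i-1}^{2n}\,\ell_i\quad(i\geq0).$$
Then $L_{i+1}$ is a successor of $L_i$, and $L_{i+r}=\gamma_nL_i$. In the tree dual to the multicurve, the $L_i$ thus form a ray without backtracking, translated by $\gamma_n$. Hence the leaves crossed by $A_{\gamma_n}$ are exactly $L_0,\dots,L_{r-1}$ and their translates under $\la\gamma_n\ra$, and all are crossed from left to right.

Let $w_i>0$ be the weight of $\ell_i$. In \eqref{eq:cos}, conjugate the term of $L_i$ by $c_0^{2n}\cdots c_{i-1}^{2n}c_i^n$. This gives
$$\la\mu,\gamma_n\ra_y=\sum_{i=0}^{r-1}w_i\,\la B(\ell_i),B(\sigma_{i,n})\ra,\qquad
\sigma_{i,n}=\rho\big(c_i^n\,c_{i+1}^{2n}\cdots c_{i+r-1}^{2n}\,c_{i+r}^n\,\delta\big).$$
We have $\ell_{k+1}^+\neq\ell_k^-$ for all $k$. Applying the north--south dynamics of the factors one after the other, we get $\sigma_{i,n}o\to\ell_i^+$ and $\sigma_{i,n}^{-1}o\to\rho(\delta)^{-1}\ell_{i+r}^-=\ell_i^-$. By (F1), $\rho(\gamma_n)$ is hyperbolic for large $n$, so the formula applies, and $B(\sigma_{i,n})\to B(\ell_i)$. Therefore $\la\mu,\gamma_n\ra_y\to\sum_iw_i>0$.
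\end{proof}

\subsection{Isometric subsurfaces}

For a nonempty geodesic lamination $\Lambda$, let $M(y,\Lambda)$ be the compact convex set of currents in $M(y)$ whose support does not cross $\Lambda$.

\begin{lemma}\label{lem:sub}
Let $(\rho,f)$ be a model of $y$, with $C(y)\geq1$. Let $\Lambda$ be a nonempty lamination with stretched leaves, such that $f$ is an isometric embedding on each component of $\HH^2\sm\Lambda$ containing a stretched line. Then for each $\mu\in M(y,\Lambda)$, some $\gamma$, hyperbolic at $y$, satisfies $\la\mu,\gamma\ra_y\neq0$.
\end{lemma}

\begin{proof}
Suppose that all these pairings vanish. We shall replace $\mu$ with a measured lamination having the same pairings, in contradiction with Lemma~\ref{lem:lam}.

There are finitely many orbits of components $R$ of $\HH^2\sm\Lambda$. The \emph{core} of $R$ is the quotient by its stabilizer of the convex hull of the limit set of that stabilizer. It is empty, a simple closed geodesic, or a compact surface with nonempty geodesic boundary; see \cite[Ch.\,4]{cb88}. A line in $R$ that is recurrent in both directions projects into the core. Hence
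$$\mu=\mu_0+\sum_S\mu_S,$$
where each $\mu_S\neq0$ is carried by the interior of a two-dimensional core $S$ on whose lifts $f$ is isometric. The current $\mu_0$ is carried by a stretched lamination $\Lambda'\supset\Lambda$, obtained by adding the one-dimensional cores and the boundaries of the two-dimensional cores of all components containing a stretched line.

Fix $S$, with fundamental group $\Gamma_S$ and boundary curves $\beta_1,\dots,\beta_b$. Its universal cover is mapped by $f$ into a totally geodesic plane preserved by $\rho(\Gamma_S)$. The transvections of this plane generate a subalgebra $\h\simeq\mathfrak{sl}_2(\R)$ of $\g$, on which $\Gamma_S$ acts through $j$. The orthogonal projection $\g\to\h$ is $\Gamma_S$-equivariant, and $B(\ell)\in\h$ for every line $\ell$ of this universal cover. So $\la\mu_S,u\ra$ and $\la\beta_i,u\ra$ depend only on the image of $u$ in $H^1(S;\h)$. This is the tangent space to the Teichm\"uller space of $S$ with free boundary lengths, and \eqref{eq:pair} defines the pairings on all of it.

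The differentials of the length functions of curves $\gamma\in\Gamma_S$ span the dual space $H_1(S;\h)$. Poincar\'e--Lefschetz duality, followed by the map $H^1(S,\partial S;\h)\to H^1(S;\h)$, sends them to the twist classes $\pm[u_\gamma]$. These classes therefore span the kernel of the restriction to $\partial S$, which is $\bigcap_i\ker\la\beta_i,\cdot\ra$. By \eqref{eq:cos}, we have $\la\mu_S,u_\gamma\ra=\la\mu,u_\gamma\ra=0$ for $\gamma\in\Gamma_S$. Hence there are real numbers $w_i$ with
\begin{equation}\label{eq:bdry}
\la\mu_S,\cdot\ra=\sum_iw_i\,\la\beta_i,\cdot\ra\quad\text{on }H^1(S;\h).
\end{equation}

We determine their signs with infinitesimal strip deformations \cite{thu86,dgk16}. Let $\alpha$ be a simple geodesic arc in $S$, orthogonal to $\partial S$ at both ends. Define $s_\alpha\in H^1(S;\h)$ like a twist class, but with the jump across a lift of $\alpha$ equal to an infinitesimal translation along a line perpendicular to that lift, in the direction of crossing. Along the lift, this Killing field is normal and nowhere zero. So the computation proving \eqref{eq:cos} expresses the pairing of $s_\alpha$ with a current of $S$ as the integral of a positive function over the lines meeting $\alpha$.

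Taking both ends of $\alpha$ on $\beta_i$, we deduce from \eqref{eq:bdry} that $w_i\geq0$. Taking arcs that cut $S$ into discs, we see that $\la\mu_S,\cdot\ra\neq0$, so some $w_i$ is positive.

Now replace each $\mu_S$ with $\sum_iw_i\beta_i$. The result is a nonzero stretched current carried by $\Lambda'$, and by \eqref{eq:bdry} it pairs with every cocycle as $\mu$ does. This is the desired contradiction.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:short}}

Let $\mathcal L$ be the space of nonempty geodesic laminations, which is compact in the Hausdorff topology. For a weighted curve $a$, consider the following condition on a pair $(y,\Lambda)\in\{C\geq1\}\times\mathcal L$:
\begin{equation}\label{eq:good}
\text{the curves of $a$ are hyperbolic at $y$, and $\la\mu,a\ra_y<-1$ for all $\mu\in M(y,\Lambda)$.}
\end{equation}
This condition is open, by Lemma~\ref{lem:cont} and because noncrossing passes to limits.

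For each $\Lambda\in\mathcal L$, some $a$ satisfies \eqref{eq:good} at $(y_0,\Lambda)$. Indeed, if $y_0\in\Delta$, then Lemma~\ref{lem:sub} applies to $\Lambda$. If $y_0\notin\Delta$, it applies to the lamination $\Lambda_f$ of Lemma~\ref{lem:stretch}, and $M(y_0,\Lambda)\subset M(y_0)=M(y_0,\Lambda_f)$. In both cases, the functions $\la\cdot,\gamma\ra_{y_0}$ have no common zero on the compact convex set $M(y_0,\Lambda)$. By compactness, finitely many of them already have none. They map $M(y_0,\Lambda)$ to a compact convex subset of a Euclidean space that avoids the origin, and a separating linear form gives $a$.

Since $\mathcal L$ is compact, there are a neighborhood $U$ of $y_0$ and a finite set $\A$ such that, for every $y\in U$ with $C(y)\geq1$ and every $\Lambda\in\mathcal L$, some $a\in\A$ satisfies \eqref{eq:good}. Shrinking $U$ gives (1). If moreover $y\notin\Delta$, then Lemma~\ref{lem:stretch} provides $\Lambda$ with $M(y,\Lambda)=M(y)$. This gives (2). \qed

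\section{Triviality of the first projection}\label{sec:flow}

We fix $c\geq1$ and use the notation $\Omega$, $D$ of Theorem~\ref{thm:flow}. We regard functions on $Y$ as functions on $\T\times\Hom$.

\subsection{A vector field}

The action of $\Mod$ on $Y$ is proper. So we can choose pairs $(U_i,\A_i)$ as in Proposition~\ref{prop:short}, with $U_i$ relatively compact, such that the translates $\phi U_i$ for $\phi\in\Mod$ form a locally finite family in $Y$ covering $\{C\geq1\}$. For $a\in\A_i$, let $U_{i,a}$ be the set of $y\in U_i\sm\Delta$ such that either $C(y)<1$, or $\la\mu,a\ra_y<-1$ for all $\mu\in M(y)$. It is open by Lemma~\ref{lem:cont}.

The sets $\phi U_{i,a}$, together with $\{C<1\}$, cover $Y\sm\Delta$. Take a subordinate smooth equivariant partition of unity. Use it to average the weighted curves $\phi(a)$, assigning the zero weighted curve to $\{C<1\}$. The result is a weighted curve $\sum_\gamma a_\gamma(y)\gamma$ whose coefficients are smooth on $Y\sm\Delta$. If $c>1$, multiply the coefficients by a smooth $\Mod$-invariant cutoff function, equal to $1$ on $\{C\geq c\}$ and to $0$ near $\{C\leq1\}$. They then extend smoothly by zero to $\Delta$.

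The following properties hold for every compact set $Q\subset Y$, including those that meet $\Delta$.
\begin{enumerate}
\item[(A1)] On $Q\sm\Delta$, only finitely many $a_\gamma$ are nonzero, these are bounded, and $\lambda_\rho(\gamma)$ has a positive lower bound where $a_\gamma\neq0$.
\item[(A2)] There is $\kappa>0$ such that $\sum_\gamma a_\gamma(y)\la\mu,\gamma\ra_y\leq-\kappa$ for all $y\in Q\sm\Delta$ with $C(y)\geq c$ and all $\mu\in M(y)$.
\item[(A3)] $a_{\phi(\gamma)}(\phi y)=a_\gamma(y)$ for all $\phi\in\Mod$.
\end{enumerate}
Set
$$W=\sum_\gamma a_\gamma W_\gamma .$$
This is a smooth $G$-invariant vector field on $\Omega$, with no component along $\T$. Any local smooth extension of its coefficients to $\T\times G^{2g}$ gives a vector field that preserves $\T\times\Hom$, so $W$ has a smooth local flow.

We make one more adjustment. Choose a smooth $\Mod$-invariant function $E$ on $Y$ with $|E-C|\leq1$. Its derivative $W\!E$ along $W$ is $G$-invariant, and it is $\Mod$-invariant by (A3) and (T1). By (A1), it is bounded on each $Q\sm\Delta$. Dividing all the $a_\gamma$ by $1+(W\!E)^2$ therefore preserves (A1)--(A3). So we may assume that $|W\!E|\leq1$.

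\begin{lemma}\label{lem:complete}
The field $W$ generates a complete flow $(\Phi_t)$ on $\Omega$. The induced flow on $\Omega/G$ commutes with $\Mod$.
\end{lemma}

\begin{proof}
Let $(j,\rho_t)$ be a trajectory in $\Omega$ defined on $[0,T)$, with $T<+\infty$. We show that it has a limit in $\Omega$; negative times are treated in the same way. Since $|W\!E|\leq1$, the function $C$ is bounded on the trajectory. By Remark~\ref{rem:compact}(c), the trajectory projects into a compact subset of $Y$. By (A1), it solves an equation
\begin{equation}\label{eq:ode}
\dot\rho_t=\sum_\gamma b_\gamma(t)\,V_\gamma(\rho_t),
\end{equation}
where the sum is finite and the $b_\gamma$ are bounded and continuous on $[0,T)$. Here $V_\gamma$ is $W_\gamma$ multiplied by a cutoff function of the translation length of $\gamma$, so it is a smooth $G$-invariant field on all of $G^{2g}$.

Extend the $b_\gamma$ by zero beyond $T$. Equation \eqref{eq:ode} is $G$-invariant and has unique absolutely continuous solutions. All the $\rho_t$ are conjugate into one compact set, so the solutions starting from them exist for a uniform time. Hence $\rho_t$ has a limit $\rho_T\in\Hom$.

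It remains to check, for $c=1$, that $\rho_T$ is not Fuchsian. Suppose it is, and let $H$ be the stabilizer of its invariant plane. By (T2) and uniqueness for \eqref{eq:ode}, we have $\rho_t\in\Hom(\Gamma,H)$ for all $t\in[0,T]$. Among actions on this plane, the Fuchsian ones form a union of connected components \cite{gol88}. So $\rho_0$ is Fuchsian, a contradiction.

Finally, let $\phi$ be an orientation-preserving automorphism of $\Gamma$. By (A3) and (T1), the field $\phi_*W$ differs from $W$ by the coboundary of a continuous function $\Omega\to\g$. Solving an ordinary differential equation in $G$, we can thus conjugate any trajectory of $\phi_*W$ by a path in $G$ to obtain a trajectory of $W$ with the same initial point. So $\Phi_t(\phi x)$ is conjugate to $\phi\Phi_t(x)$.
\end{proof}

\subsection{Decrease of the Lipschitz constant}

Let $x=(j,\rho)\in\Omega$ satisfy $C(x)\geq c$. Choose a model $(\rho',f)$ with $\rho'$ in the closure of the conjugacy class of $\rho$, and set $x'=(j,\rho')\in\Omega$. The flow is continuous and commutes with conjugation, so $C(\Phi_tx)=C(\Phi_tx')$ for all $t$. Lemma~\ref{lem:var} and (A2) give
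$$C(\Phi_{-t}x)\geq C(x)+\kappa t-O(t^2)\qquad\text{as }t\to0^+,$$
where $\kappa>0$ is uniform over compact subsets of $Y$.

Thus, along a trajectory, the continuous function $C$ has left upper Dini derivative at most $-\kappa$ at each time when $C\geq c$. It follows that the set of these times is empty or an interval unbounded below, and that $C$ decreases strictly on it. If a forward trajectory stayed in $\{C\geq c\}$, it would project into a compact subset of $Y$, by Remark~\ref{rem:compact}(c). Then $C$ would decrease at a uniform rate forever, which is impossible. This proves Theorem~\ref{thm:flow}(1).

Define the entrance time
$$\tau(x)=\sup\{t\in\R\mid C(\Phi_tx)\geq c\}\in[-\infty,+\infty).$$
The sets $\{\tau<t\}=\{C\circ\Phi_t<c\}$ and $\{\tau>t\}=\{C\circ\Phi_t>c\}$ are open, so $\tau$ is continuous. It is invariant under $G$ and $\Mod$, and
$$\tau(\Phi_tx)=\tau(x)-t,\qquad D=\{\tau<0\}.$$

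\subsection{End of the proof of Theorem~\ref{thm:flow}}

By a partition of unity on the image of $D$ in $Y$, choose a smooth function $\nu$ on $D$, invariant under $G$ and $\Mod$, such that
$$0<\nu\leq\min(1,|\tau|),\qquad\nu=1\ \text{ on }\{\tau\leq-2\}.$$
The trajectories of $\nu W$ are reparametrized trajectories of $W$. Along them, $\tau$ varies at speed at most $|\tau|$, so it cannot reach $0$ in finite time. Hence $\nu W$ generates a complete flow $(\Psi_t)$ on $D$.

All forward trajectories of $\Phi$ and of $\Psi$ enter the set $\{\tau<-2\}$ and stay there, and on that set the two flows agree for positive times. Therefore the expressions
$$h(x)=\Psi_{-t}\Phi_t(x)\quad(x\in\Omega),\qquad h'(x)=\Phi_{-t}\Psi_t(x)\quad(x\in D)$$
do not depend on $t$ once $t$ is large, and one value of $t$ works on a neighborhood of any given point. They define mutually inverse smooth $G$-equivariant maps $h:\Omega\to D$ and $h':D\to\Omega$. Moreover $h(x)=\Phi_{s(x)}(x)$, where
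$$s(x)=\int_0^t\big(1-\nu(\Psi_{-r}\Phi_tx)\big)\,dr\geq0$$
for large $t$. The function $s$ is continuous and $G$-invariant, which proves (2). Assertion (3) follows from Lemma~\ref{lem:complete} and the invariance of $\nu$. \qed

\subsection{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:ads}}

Take $c=1$, so that $D/G=\Dom$. The map $h$ preserves $j$ and commutes with conjugation. It therefore descends to the required homeomorphism, both on quotients by conjugation and on character varieties. The homotopy $x\mapsto\Phi_{rs(x)}(x)$, for $0\leq r\leq1$, joins the identity to $h$. It descends as well, and it preserves $D$ because $s\geq0$. So $h_j$ is a homotopy inverse of the inclusion. This proves Theorem~\ref{thm:main}.

Now let $G=\PSL$. The flow preserves each connected component $\Rep_k$, which gives the first two assertions of Corollary~\ref{cor:ads}. If $k\neq0$, the representations of Euler class $k$ form a smooth manifold on which $G$ acts freely and properly. Hence $h_j$ is a diffeomorphism from $\Rep_k$ onto the fiber over $j$. By Hitchin \cite[Th.\,10.8]{hit87}, $\Rep_k$ is diffeomorphic to a complex vector bundle of rank $g-1+|k|$ over $\mathrm{Sym}^{2g-2-|k|}(\Sigma)$.

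Finally, the closure of the fiber is $\{\tau\leq0\}=\{C(j,\cdot)\leq1\}$, which is compact by Remark~\ref{rem:compact}(c). In a flow box around a point where $\tau=0$, this set is the region on one side of the graph of the continuous function $\tau$ over a transversal. It is therefore a topological manifold with boundary $\{C(j,\cdot)=1\}$. \qed

\end{document}
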